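\documentclass[a4paper,11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm,enumerate,hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathcal H}
\newcommand{\MoM}{{\rm MoM}}
\newcommand{\Fu}{\overline F}
\newcommand{\Fl}{\underline F}
\newcommand{\ang}[1]{\langle #1\rangle}

\begin{document}
\title{Moments of Moments and Maxima of $L$-Functions in Symplectic, Orthogonal and Unitary Families}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We determine the order of magnitude of the moments of moments, for all positive real values of both exponents, in families of $L$-functions of each of the three symmetry types. This establishes the phase transitions predicted by Claeys, Forkel and Keating, together with further phases that integer moments do not detect. We also prove Fyodorov--Hiary--Keating tightness for the maximum on a unit interval starting at the central point. Its right tail has order $ye^{-2y}$ in unitary and orthogonal families, but $e^{-y}$ in symplectic ones. Over $\mathbb Q$ the lower bounds are unconditional and the upper bounds assume the Generalized Riemann Hypothesis. For hyperelliptic curves over any fixed finite field of odd order, and for the classical compact groups, all results are unconditional.
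\end{abstract}

\section{Introduction}

A family of $L$-functions is expected to behave, near the central point, like the characteristic polynomials of one of the classical compact groups \cite{KS}. Moments of moments are a demanding test of this expectation. One integrates a power of the $L$-function along a piece of the critical line, and averages a power of the result over the family. Depending on the two exponents, the average is carried by typical members of the family, by members with one very high peak somewhere in the interval, or by members that are very large close to the central point. In this paper we locate all the transitions between these regimes and find the order of magnitude in each of them, logarithmic corrections included. The maximum of the $L$-function is an endpoint case of the same analysis.

\subsection{Context}

Moments of moments were introduced by Fyodorov, Hiary and Keating \cite{FHK,FK} in their study of extreme values. For $U(N)$ and an integer outer exponent $m$, their order was found by Fahs \cite{Fahs}. Assiotis and Najnudel \cite{AN} obtained supercritical asymptotics for circular ensembles, including a range of non-integer $m$, and the limit law of the maximum in these ensembles has been identified \cite{LNPZ}. For the orthogonal and symplectic groups and integer $m$, Claeys, Forkel and Keating \cite{CFK} showed that the phase transitions depend on the group. In \cite[Section 5.2]{CFK} they predicted the same transitions for orthogonal and symplectic families of $L$-functions. That prediction is our starting point.

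Most arithmetic results concern the Riemann zeta function, for which there is no central point. Arguin, Ouimet and Radziwi\l\l{} \cite{AOR} found the typical exponent of its short moments, Harper \cite{Har19} bounded the critical one, and Curran \cite{Cur} treated $m=2$. Arguin, Bourgade and Radziwi\l\l{} \cite{ABR1,ABR2} proved tightness of its maximum and found the order of the right tail. For Dirichlet characters to a prime modulus, Atherfold \cite{Ath} proved upper bounds for low moments of the mean square and for the maximum, and conjectured the order of the right tail of the latter.

For quadratic families, Gao and Zhao \cite{GZ} proved sharp upper bounds for shifted moments, under the Generalized Riemann Hypothesis (GRH) and over function fields. Such bounds can be integrated when $m$ is an integer. Transitions caused by the central point have been found for mean squares of \emph{random} Euler products by Harper \cite{Har18} and by Atherfold, Gerspach and Hamdan \cite{AGH}. We know of no earlier determination of the phase diagram, or of the maximum up to a bounded factor, in a symplectic or orthogonal family of $L$-functions.

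\subsection{Statement of Results}

We consider the following random entire functions $F$, each with a parameter $N\to\infty$. The probability measure is always uniform, or Haar.
\begin{enumerate}[(F1)]
\item \emph{Unitary.} $F(z)=L(\frac12+z,\chi)$, with $\chi$ a non-principal character modulo a prime $q$, and $N=\log q$.
\item \emph{Symplectic.} $F(z)=L(\frac12+z,\chi_D)$, with $1<D\le X$ a fundamental discriminant, and $N=\log X$.
\item \emph{Orthogonal.} $F(z)=L(\frac12+z,E\otimes\chi_D)$ in the analytic normalization, with $E/\mathbb Q$ a fixed elliptic curve of conductor $N_E$. Here $D$ and $N$ are as in (F2), and $D\equiv1\bmod 4$ lies in a fixed invertible class modulo $8N_E$. Either root number is allowed.
\item \emph{Symplectic.} $F(z)=\mathcal L(q^{-1/2}e^{-\pi z/2},\chi_D)$, where $\mathcal L$ is the numerator of the zeta function of $y^2=D(x)$, and $D\in\mathbb F_q[x]$ is monic and squarefree of odd degree $N+1$. The odd prime power $q$ is fixed.
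\item \emph{Matrices.} $F(z)=\det(I-e^{-\pi z/2}U)$, with $U$ in $U(N)$, $Sp(N)$, $O(N)$, $SO(N)$ or $SO^-(N)$.
\end{enumerate}
Let $\sigma=0,1,-1$ for the unitary, symplectic and orthogonal types respectively, and put
\[
\psi(s)=(1+\sigma^2)s^2+\sigma s .
\]
For real $m,\alpha>0$ write $a=m\alpha$ and
\[
\MoM(m,\alpha)=\E\Big(\int_0^1|F(it)|^{2\alpha}dt\Big)^m .
\]
We also allow $\alpha=\infty$ with any $a>0$. Then $m=0$, and $\MoM$ means $\E\max_{0\le t\le1}|F(it)|^{2a}$. Define exponents $(\rho,\theta)$ by the following table, in which $a_c=\max(1,1/\alpha)$.
\[
\begin{array}{c|ccc}
 & a<a_c & a=a_c & a>a_c\\ \hline
\alpha<1 & (m\alpha^2,\ 0) & (1,\ 1) & (a^2+1-m,\ 0)\\
\alpha=1 & (m,\ -m/2) & (1,\ 0) & (a^2+1-m,\ 0)\\
\alpha>1 & (2a-m,\ -3a/2) & (2-m,\ -1/2) & (a^2+1-m,\ 0)
\end{array}
\]
\emph{In both theorems, the upper bounds for (F1)--(F3) assume GRH for the members of the family. All other assertions are unconditional.}

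\begin{theorem}\label{thm:mom}
In each of the families (F1)--(F5), for all $a>0$ and $0<\alpha\le\infty$, as $N\to\infty$,
\[
\MoM(m,\alpha)\asymp\begin{cases}
N^{\rho}(\log N)^{\theta}, & \psi(a)-m<\rho,\\
N^{\rho}(\log N)^{\theta+1}, & \psi(a)-m=\rho,\\
N^{\psi(a)-m}, & \psi(a)-m>\rho .
\end{cases}
\]
\end{theorem}

To describe typical members of a family, set
\[
Z_\alpha=\Big(N\int_0^1|F(it)|^{2\alpha}dt\Big)^{1/\alpha},\quad Z_\infty=\max_{0\le t\le1}|F(it)|^2,\quad
(\beta,\gamma)=\begin{cases}(\alpha+1/\alpha,\,0),&\alpha<1,\\ (2,\,1/2),&\alpha=1,\\ (2,\,3/2),&\alpha>1.\end{cases}
\]

\begin{theorem}\label{thm:max}
In each of the families (F1)--(F5), and for $0<\alpha\le\infty$, the random variables
$\log Z_\alpha-\beta\log N+\gamma\log\log N$ are tight as $N\to\infty$. Moreover, uniformly for $1\le y\le\sqrt{\log N}$,
\[
\PP\Big(\max_{0\le t\le1}|F(it)|>\frac{e^yN}{(\log N)^{3/4}}\Big)\asymp
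\begin{cases} ye^{-2y}&\text{for the unitary and orthogonal types},\\ e^{-y}&\text{for the symplectic type}.\end{cases}
\]
\end{theorem}

\begin{remark}
In (F4) and (F5), $t\in[0,1]$ parametrizes a quarter of the circle. The other quarters are obtained by complex conjugation and $U\mapsto-U$ (the twist by a non-square constant in (F4), and rotations for $U(N)$). So both theorems also hold on the whole circle. For $m\in\mathbb N$ we recover the orders of magnitude in \cite{Fahs,CFK}.
\end{remark}

\begin{remark}
For (F1), Theorem \ref{thm:max} proves under GRH the tail estimate of \cite[Conjecture 2]{Ath}, and proves its lower bound unconditionally. (That conjecture uses $[-\frac12,\frac12]$. Our proof applies unchanged to $F(z-i/2)$.) The upper bounds of Theorem \ref{thm:mom}, taken for all $a$, imply the Lindel\"of hypothesis in the conductor aspect. We do not determine leading constants.
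\end{remark}

\subsection{Proof Strategy and Outline}

When $m$ is not an integer, Fubini's theorem does not reduce the problem to shifted moments. We instead compare the partial sums of $\log F$, at boundedly many points, with a Gaussian branching walk in which the point $t=0$ plays a special role. The comparison loses only a constant factor, even on very rare events.

We write $\lesssim$ for inequalities up to a constant, which may depend on the family, on $a,\alpha$, and on a bound $\ell$ for the number of points involved. Throughout, $N$ is large and $\kappa=\log2$. Let $\Lambda_j=2^{-j}N$, and let $n$ be the largest integer with $\Lambda_n\ge\Lambda_*$, where $\Lambda_*$ is a large constant. Put
\[
T_h=2^{\beta h}(h+1)^{-\gamma},\qquad U_h=2^{(\rho+m)h}(h+1)^\theta .
\]
The table shows that $\theta>-1$ whenever $\psi(a)=\rho+m$. Hence Theorem \ref{thm:mom} is equivalent to
\begin{equation}\label{eq:goal}
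\E Z_\alpha^a\asymp\sum_{r=0}^n2^{\psi(a)r}U_{n-r}.
\end{equation}
The $r$-th term is the contribution of $t\asymp2^{-r}$.

\paragraph{The inputs.} For large $\Re z$ we have $\log F(z)=\sum_p\sum_{k\ge1}c(p,k)e^{-k\nu_pz}$. Over $\mathbb Q$, $p$ is a prime and $\nu_p=\log p$. In (F4), $p$ is a monic irreducible and $\nu_p=\frac\pi2\deg p$. In these cases $|c(p,k)|\le2|p|^{-k/2}$. In (F5), $p\in\mathbb N$, $\nu_p=\frac\pi2p$, $c(p,1)=-{\rm Tr}\,U^p/p$, and the other coefficients vanish. The \emph{level} of $p$ is the least $j\ge1$ with $\nu_p\le2^j$. Define
\begin{gather*}
P_j(z)=\sum_{p\text{ of level }j}\ \sum_{k=1,2}c(p,k)e^{-k\nu_pz},\qquad Y_j(t)=2\Re P_j(it),\\
M_j(t)^2=C_0\int_{|\Re w|\le3}|P_j(it+2^{-j}w)|^2\frac{d^2w}{1+|w|^2}.
\end{gather*}
By Cauchy's estimates we can fix $C_0$ so that $w\mapsto P_j(it+2^{-j}w)$ and its derivative are bounded by $M_j(t)/2$ on $|w|\le2$. Thus, for $|t-t'|\le2^{-j}$,
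\begin{equation}\label{eq:cont}
|Y_j(t')|\le M_j(t),\qquad |Y_j(t')-Y_j(t)|\le2^j|t-t'|M_j(t),\qquad M_j(t')\le2M_j(t).
\end{equation}

A \emph{polynomial} $Q$ of level $j$ and degree at most $k$ is an integral, against a finite signed measure, of products of at most $k$ factors $\Re P_j(z)$ or $\Im P_j(z)$ with $|\Re z|\le3\cdot2^{-j}$. We write $\|Q\|$ for the total variation of the measure. Both $Y_j(t)$ and $M_j(t)^2$ are polynomials of bounded norm.

A set $A\subset[0,1]$ is \emph{$d$-separated at level $j$} if $d\le j$, its points are at least $2^{d-j}$ apart, and none lies in $(2^{-d-j},2^{d-j})$. Let $\Gamma_j(t)$ be independent Gaussian variables with $\E e^{s\Gamma_j(t)}=2^{\psi(s)}$ if $t\le2^{-j}$ (a \emph{central step}), and $\E e^{s\Gamma_j(t)}=2^{s^2}$ otherwise (a \emph{bulk step}).

\begin{lemma}\label{lem:input}
There are $\delta>0$ and a second law for $(P_j)$, with expectation $\mathbf E$, under which the $P_j$ are independent, such that the following hold.
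\begin{enumerate}[(a)]
\item $\mathbf EM_j(t)^{2k}\le(Ck)^k$ for $k\ge1$. If $A$ is $d$-separated at level $j$ and $|A|\le\ell$, then the characteristic functions of $(Y_j(t))_{t\in A}$ under $\mathbf E$ and of $(\Gamma_j(t))_{t\in A}$ differ at $\xi$ by $O(2^{-d}(1+|\xi|)^3)$.
\item If $Q_j$ has level $j$ and degree at most $k_j$, and $\sum k_j2^j\le\delta N$, then
$|\E\prod Q_j-\prod\mathbf EQ_j|\le e^{-\delta N}\prod\|Q_j\|$.
\item $\E|F(iu)|\lesssim_\varepsilon e^{\varepsilon N}(1+|u|)^C$ for all real $u$ and all $\varepsilon>0$.
\item Assume GRH in (F1)--(F3). For $0\le J\le n$ and $t\in[0,1]$,
\[
2\log|F(it)|\le\sum_{j\le J}Y_j(t)+C\sum_{j\le J}2^{j-J}M_j(t)+C\Lambda_J .
\]
\end{enumerate}
\end{lemma}

\paragraph{The comparison.} Let $d\ge d_1$, where $d_1$ is a large constant, and suppose $2^d\le\Lambda_j$. A \emph{cell} is an interval $[kd^{-2},(k+1)d^{-2})$, $k\in\mathbb Z$, that meets $[-d^{1/20},d^{1/20}]$. A \emph{box} of level $j$ and depth $d$ is an event
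\[
B=\{M_j(t)\le d^{1/10}\text{ for }t\in A\}\cap\{Y_j(t)\in\mathcal C_t\text{ for }t\in A'\}.
\]
Here $A'\subset A\subset[0,1]$, $|A|\le\ell$, the $\mathcal C_t$ are cells, and $A'$ is empty or $d/2$-separated at level $j$. The \emph{weight} of the box is $\mathfrak g(B)=\prod_{t\in A'}\PP(\Gamma_j(t)\in\mathcal C_t)$.

\begin{lemma}\label{lem:sieve}
For $j\le J\le n$ let $B_j$ be a box of level $j$ and depth $d_j$, with $\sum d_j^{-2}\le1$. Then
\[
\PP\Big(\bigcap B_j\Big)=\Big(1+O\Big(\sum d_j^{-2}\Big)\Big)\prod\mathfrak g(B_j).
\]
\end{lemma}

For upper bounds we must also handle everything outside the boxes. Let
\[
S_j(t)=\sum_{i\le j}\max\big(-\Lambda_i,\min(Y_i(t),\Lambda_i)\big),\qquad b(t,t')=\max\{j\le n:|t-t'|\le2^{-j}\}.
\]
Let $0\in A\subset[0,1]$ and $|A|\le\ell$. The \emph{clusters} of $A$ at level $j$ are the classes of the equivalence relation generated by $|t-t'|\le2^{-j}$. Give each cluster at each level an independent step, central for the cluster of $0$ and bulk for the others. Let $G_j(t)$ be the sum of the first $j$ steps of $t$. For a function $\varphi\ge0$ of an array, write $\varphi^w(x)=\sup_{\|x'-x\|_\infty\le w}\varphi(x')$.

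\begin{lemma}\label{lem:dom}
Let $\Sigma$ be a set of boundedly many levels which contains $0$, $n$ and all $b(t,t')$ with $t,t'\in A$. Put $d_j={\rm dist}(j,\Sigma)$. There is an integer-valued random variable $H\ge1$ such that, for all $K$, $w$ and $\varphi\ge0$,
\begin{equation}\label{eq:dom}
\E\big[\varphi\big((S_j(t))_{j\le n,\,t\in A}\big);H=w\big]\le C_Ke^{-Kw}\,\E\varphi^{Cw}\big((G_j(t))_{j\le n,\,t\in A}\big).
\end{equation}
For $t\in A$ and $t'\in[0,1]$ we have
\begin{align}
|S_j(t')-S_j(t)|+|S_j(t)-S_{j-1}(t)|&\le C(H+d_j^{1/20}) &&\text{if }|t-t'|\le2^{-j},\label{eq:path}\\
|F(it')|^2&\le e^{S_n(t)+CH}&&\text{if }|t-t'|\le2^{-n}.\label{eq:Fup}
\end{align}
Only \eqref{eq:Fup} uses GRH. If $B_1,\dots,B_{j_*}$ are boxes as in Lemma \ref{lem:sieve}, then a version of \eqref{eq:dom} holds for the increments after level $j_*$, with the left side restricted to $\bigcap B_j$ and the right side multiplied by $\prod\mathfrak g(B_j)$.
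\end{lemma}

The constant $C$ does not depend on $K$. Whenever we use \eqref{eq:dom} we sum over $w$, with $K$ large enough to absorb all factors $e^{O(w)}$. The last tool is a standard pair of ballot estimates. For a walk of length $h$ write $\ang k=\min(k,h-k)$.

\begin{lemma}\label{lem:ballot}
Fix $K\ge1$. Let $W$ be a Gaussian walk started at $x\ge0$, with step variance $2\kappa$ and drift at most $K/\sqrt h$ in absolute value. For $y\ge0$,
\[
\PP\big(W_k\ge-K\ang k^{1/10}\text{ for }k\le h,\ W_h\in[y,y+1]\big)\lesssim(1+x)(1+y)h^{-3/2}e^{-|x-y|/\sqrt h}.
\]
There is $x_0$ such that, for $x_0\le x,y\le K\sqrt h$,
\[
\PP\big(W_k\ge\ang k^{1/10}\text{ for }k\le h,\ W_h\in[y,y+1]\big)\gtrsim xyh^{-3/2}.
\]
\end{lemma}

These lemmas are proved in Sections \ref{sec:input} and \ref{sec:comp}. The upper bounds follow in Section \ref{sec:upper} and the lower bounds in Section \ref{sec:lower}.

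Several ideas are borrowed. Lemma \ref{lem:input}(d) is Soundararajan's inequality \cite{Sou}, and stopping it at the first abnormally large block is due to Harper \cite{Har13}. Polynomial approximation of the events that prescribe a path comes from \cite{ABR1,ABR2}; see also \cite{Har23}. The barrier and second moment arguments go back to Bramson \cite{Bra}. We use a curved barrier like that of Roberts \cite{Rob}, and the exponents $\gamma$ are those of branching random walk \cite{HS}. Lemma \ref{lem:euler} develops an observation from \cite{ABR2}.

\section{Proof of Lemma \ref{lem:input}}\label{sec:input}

\textbf{The law $\mathbf E$, and (b).} In (F1) we replace the $\chi(p)$ by independent uniform points of the unit circle. In (F2)--(F4) we replace the $\chi_D(p)$ by independent variables equal to $0$ with probability $1/(|p|+1)$, and otherwise to $\pm1$ with equal probability. In (F3) the values at $p\mid2N_E$ are constant and are kept.

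A product of $k_j$ factors of each level $j$ expands into at most $\exp(C\sum k_j2^j)$ monomials in the character values, with coefficients bounded in the same way. Each monomial involves primes whose product $R$ also obeys this bound. Its two expectations differ by $O(|R|^Ce^{-cN})$. This follows from orthogonality in (F1), and from the elementary count of squarefree elements in a residue class, with square-root error, in (F2)--(F4). So (b) holds for small $\delta$.

In (F5) we replace ${\rm Tr}\,U^p$ by $\sqrt p\,\xi_p-\sigma1_{2\mid p}$, with $\xi_p$ independent standard Gaussians (complex if $\sigma=0$). Joint moments of traces and their conjugates agree exactly with this model when the sum of the powers $p$, counted with multiplicity, is at most $N/2$ \cite{DE,HR}. The case $SO^-(N)$ follows from $O(N)$ and $SO(N)$.

\medskip\noindent\textbf{(a).} Under $\mathbf E$, and for $|\Re z|\le3\cdot2^{-j}$, the variable $P_j(z)$ is uniformly subgaussian, by Hoeffding's inequality in the arithmetic cases. Minkowski's inequality gives the bound for $M_j$.

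Up to $O(2^{-j})$, the mean and covariance of $Y_j$ are
\[
\sigma\sum_pw_p'\cos(2\nu_pt),\qquad 2\sum_pw_p\big(\cos\nu_p(t-t')+\sigma^2\cos\nu_p(t+t')\big).
\]
Here $w_p=w'_p=1/|p|$, except that in (F3) $w_p=\lambda_E(p)^2/p$ and $w_p'=(2-\lambda_E(p)^2)/p$. (In (F5), $|p|=p$, and the first sum runs over those $p$ for which $2p$ has level $j$.) We use the prime number theorem, its function field version, and its Rankin--Selberg version $\sum_{p\le x}\lambda_E(p)^2\log p=x+O(xe^{-c\sqrt{\log x}})$ \cite[Chapter 5]{IK}. By partial summation, for $|x|\le2$ and for either weight, $\sum w_p\cos\nu_px$ is both $\kappa+O(2^{-j}+2^j|x|)$ and $O(2^{-j}/|x|)$. So on a $d$-separated set the mean and covariance are those of $\Gamma_j$, up to $O(2^{-d})$. In the arithmetic cases the third absolute moments of the summands add up to $O(2^{-j})$, and Lindeberg's replacement completes the proof.

\medskip\noindent\textbf{(c).} In (F1)--(F3) the same bound holds for $\E|F(iu)|^2$. This is classical for (F1), and follows from Heath-Brown's quadratic large sieve for (F2) and (F3) \cite{HB,SY}. In (F4) it is the Lindel\"of bound, a consequence of Weil's theorem. In (F5) each coefficient of the characteristic polynomial has mean square $O(N)$, because the exterior powers of the standard representation are multiplicity free with $O(N)$ components.

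\medskip\noindent\textbf{(d).} For $J=0$ this is the convexity bound. For $\lambda=2^J\ge2$ and $z=1/\lambda+it$, Soundararajan's inequality states that
\[
\log|F(it)|\le\Re\sum_{k\nu_p\le\lambda}c(p,k)e^{-k\nu_pz}\Big(1-\frac{k\nu_p}\lambda\Big)+O\Big(\frac N\lambda+1\Big).
\]
See \cite{Sou,Cha} for $L$-functions satisfying GRH, and \cite{BFKR} for the polynomial case, where one only uses that the zeros lie on a circle. The sum equals $\sum_{j\le J}(P_j(z)+P_j'(z)/\lambda)+O(1)$. Finally $P_j(z)+P_j'(z)/\lambda=P_j(it)+O(2^{j-J}M_j(t))$. \qed

\section{Proof of Lemmas \ref{lem:sieve}, \ref{lem:dom} and \ref{lem:ballot}}\label{sec:comp}

We first show that for every box $B$ of depth $d$ there are polynomials $Q,Q'$, of degree at most $2^{d/2}$ and norm at most $\exp(2^{d/2})$, such that
\begin{equation}\label{eq:sandwich}
0\le Q-1_B\le Q',\qquad \mathbf EQ=(1+O(d^{-2}))\mathfrak g(B),\qquad \mathbf EQ'=O(d^{-2})\mathfrak g(B).
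\end{equation}
Let $\Delta=2^{d/(10\ell+40)}$. Selberg's functions \cite{Vaa} satisfy $f_t^-\le1_{\mathcal C_t}\le f_t^+$ and $\int(f_t^+-f_t^-)=O(1/\Delta)$, and have Fourier transforms supported in $[-\Delta,\Delta]$. On $\mathbb R^{A'}$ put
\[
f=\prod_tf_t^+,\qquad f'=\sum_t(f_t^+-f_t^-)\prod_{t'\ne t}f_{t'}^+ .
\]
Then $0\le f-\prod1_{\mathcal C_t}\le f'$, $\int f=O(1)$ and $\int f'=O(1/\Delta)$. Write $Y=(Y_j(t))_{t\in A'}$. Since $\Delta^{\ell+3}2^{-d/2}\le1/\Delta$, Fourier inversion and Lemma \ref{lem:input}(a) give $\mathbf Ef(Y)=\mathfrak g(B)+O(1/\Delta)$ and $\mathbf Ef'(Y)=O(1/\Delta)$.

Let $\mathsf T,\mathsf T'$ be the Taylor polynomials of $f,f'$ of degree $2k-1$, with $k=\lceil\Delta^3\rceil$, evaluated at $Y$. Both remainders are bounded by $\mathsf R=C\Delta^\ell(\ell\Delta|Y|)^{2k}/(2k)!$, and $\mathbf E\mathsf R\le C\Delta^\ell(C\Delta^2/k)^k=O(1/\Delta)$. Take
\[
Q=\mathsf T+\mathsf R,\qquad Q'=\mathsf T'+3\mathsf R+\sum_{t\in A}\big(M_j(t)/d^{1/10}\big)^{2k'},\qquad k'=\lfloor cd^{1/5}\rfloor .
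\]
(If $A'$ is empty, take $\mathsf T=1$ and $\mathsf T'=\mathsf R=0$.) For small $c$ the last sum has mean at most $\ell e^{-k'}$. Since $\mathfrak g(B)\ge\exp(-Cd^{1/10})$, we obtain \eqref{eq:sandwich}. The norms are $e^{O(\Delta)}$.

\medskip\noindent\textbf{Proof of Lemma \ref{lem:sieve}:} By telescoping, as in the Brun--Hooley sieve \cite{FH},
\[
\prod_jQ_j-\sum_jQ_j'\prod_{i\ne j}Q_i\le\prod_j1_{B_j}\le\prod_jQ_j .
\]
The degree at level $j$ is at most $\Lambda_j^{1/2}$, and $\sum_{j\le n}2^j\Lambda_j^{1/2}\lesssim N\Lambda_*^{-1/2}$. So Lemma \ref{lem:input}(b) applies. Its error $e^{-\delta N+O(\sqrt N)}$ is negligible, because $\prod\mathfrak g(B_j)\ge e^{-O(n^2)}$. Now use \eqref{eq:sandwich}. \qed

\medskip\noindent\textbf{Proof of Lemma \ref{lem:dom}:} Put $M_j=\max_{t\in A}M_j(t)$. Let $j_0$ be the first level with $M_j>\Lambda_j^{3/4}$, or $n+1$ if there is none up to $n$. A level $j<j_0$ is \emph{regular} if $d_j\ge d_1$ and $M_j\le d_j^{1/20}$. Otherwise it is \emph{irregular}, and we put $k_j=\lfloor M_j\rfloor+1$. Define
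\[
H=\lceil\Lambda_{j_0}\rceil+\sum_{j\text{ irregular}}k_j .
\]
Then $M_j\le H+d_j^{1/20}$ for $j<j_0$, and $\sum_{j\ge j_0}\Lambda_j\le2H$. With \eqref{eq:cont} this gives \eqref{eq:path}. Since $d_j\le n-j$, Lemma \ref{lem:input}(d) with $J=j_0-1$ gives \eqref{eq:Fup}.

At a regular level, two points of $A$ are either within $2^{-j-d_j}$ of each other, or more than $2^{d_j-1-j}$ apart. Choose one representative in each cluster, taking $0$ for its own cluster. The representatives are $d_j/2$-separated, and $Y_j$ varies by at most $2^{-d_j}d_j^{1/20}$ within a cluster.

A \emph{pattern} specifies $j_0$, the irregular levels and the numbers $k_j$. It determines $H=w$. Fix a pattern, and at each regular level fix the cells containing the values of $Y_j$ at the representatives. We majorize the indicator of this event by a product of nonnegative polynomials, and attach a number $\varpi_j$ to each factor.
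\begin{itemize}
\item At a regular level we use $Q$ from \eqref{eq:sandwich}, with $\varpi_j=(1+Cd_j^{-2})\mathfrak g(B_j)$.
\item At an irregular level we use $\sum_t(2M_j(t)/k_j)^{2k_j}$, or $1$ if $k_j=1$, with $\varpi_j=(C/k_j)^{k_j}$.
\item If $j_0\le n$ we use $\sum_t(M_{j_0}(t)/\Lambda_{j_0}^{3/4})^{2k}$, where $k=\lfloor\delta\Lambda_{j_0}/4\rfloor$, with $\varpi_{j_0}=(C\Lambda_{j_0}^{-1/2})^k$. Later levels are ignored.
\end{itemize}
Each factor has $\mathbf E$-mean at most $\varpi_j$ and norm at most $\varpi_j\exp(C\Lambda_j^{1/2})$. Below $j_0$ the degrees are at most $4\Lambda_j^{3/4}$, and $\sum_{j\le n}4\Lambda_j^{3/4}2^j\le\delta N/2$ if $\Lambda_*$ is large. By Lemma \ref{lem:input}(b), the event has probability at most $2\prod\varpi_j$.

Consider the Gaussian event on which the steps at regular levels lie in the same cells, and all other steps lie in $[-1,1]$. There are $O(w)$ other levels, so its probability is at least $C^{-w}\prod\mathfrak g(B_j)$. Any value of $G$ on this event is within $Cw$ of any value of $S$ on the first event. Different choices of cells give disjoint Gaussian events. So the pattern contributes at most
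\[
C^w\prod_{j\le \min(j_0,n)\text{ not regular}}\varpi_j\ \cdot\ \E\varphi^{Cw}(G)
\]
to the left side of \eqref{eq:dom}. For any $K'$, the sum over all patterns of $e^{K'w}$ times this product of the $\varpi_j$ is
\[
\lesssim_{K'}\ \prod_{j\le n}\Big(1+\sum_k(Ce^{K'}/k)^k\Big)\sum_{j_0\le n+1}e^{C_{K'}\Lambda_{j_0}-c\Lambda_{j_0}\log\Lambda_{j_0}},
\]
where $k>d_j^{1/20}$ unless $d_j<d_1$. Each value of $d_j$ occurs boundedly often, so this is $O_{K'}(1)$. This proves \eqref{eq:dom}.

For the last assertion, define $j_0$ and $H$ using only the levels after $j_*$, and include the majorants $Q$ of $B_1,\dots,B_{j_*}$ in the product. \qed

\medskip\noindent\textbf{Proof of Lemma \ref{lem:ballot}:} Conditioning on $W_h$ removes the drift. In view of the density of $W_h$, it suffices to show that for a bridge from $x$ to $y$ the two probabilities are $\lesssim(1+x)(1+y)/h$ and $\gtrsim xy/h$. We embed the walk in a Brownian bridge, and write the formulae for unit variance.

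With probability bounded below, independently of the walk, the bridge stays within $1+\ang k^{1/10}$ of its chord on every $[k,k+1]$. So for the first bound we may require it to stay above $-K'(1+\ang s^{1/10})$ at all real times $s$. Its minimum exceeds $-2K'$ with probability $O((1+x)(1+y)/h)$. Otherwise the minimum $-u$ is attained at a time $s$ with $\ang s\ge(u/2K')^{10}$. The joint density of $(u,s)$ is
\[
\sqrt{\frac{2h}\pi}\,\frac{(x+u)(y+u)}{(s(h-s))^{3/2}}\exp\Big(\frac{(x-y)^2}{2h}-\frac{(x+u)^2}{2s}-\frac{(y+u)^2}{2(h-s)}\Big)\lesssim\frac{(x+u)(y+u)}{h\ang s^{3/2}},
\]
and integration gives the first bound.

For the second, the bridge stays positive with probability $1-e^{-2xy/h}\asymp xy/h$. Brownian motion killed at $0$ has transition density $O(xus^{-3/2}e^{-(x-u)^2/2s})$. So the probability of staying positive, but being below $k^{1/10}$ at some integer $k\le h/2$, is
\[
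\lesssim\frac{xy}h\sum_{k\ge1}k^{-3/2}\int_0^{k^{1/10}}u^2e^{-(x-u)^2/2k}\,du .
\]
The sum tends to $0$ as $x\to\infty$. The times $k>h/2$ are symmetric. \qed

\section{Proof of the upper bounds}\label{sec:upper}

\subsection{The cases $m\ge1$ and $\alpha<1$}\label{sec:cluster}

Write $m=\ell+\vartheta$ with $\ell\ge0$ an integer and $0<\vartheta\le1$. Let $\mu(du)=|F(iu)|^{2\alpha}du$ on $[0,1]$, so that
\[
\MoM(m,\alpha)=\E\int\mu([0,1])^\vartheta\,\mu(dt_1)\cdots\mu(dt_\ell).
\]
Put $t_0=0$. Let $\mathcal W_{k,j}$ be the set of $u$ whose nearest point among $t_0,\dots,t_\ell$ is $t_k$, and for which $b(u,t_k)=j$. It has length at most $2^{1-j}$. With $A_{k,j}=2^{-j+\alpha^2(n-j)}e^{\alpha S_j(t_k)}$ we have
\[
\mu([0,1])^\vartheta\le\sum_{k,j}\mu(\mathcal W_{k,j})^\vartheta\le\sum_{k,j}\big(A_{k,j}^\vartheta+A_{k,j}^{\vartheta-1}\mu(\mathcal W_{k,j})\big).
\]
By \eqref{eq:Fup} and \eqref{eq:dom}, we may now replace $|F|^2$ by $e^{G_n}$ and $S$ by $G$. A point $u\in\mathcal W_{k,j}$ shares the steps of $t_k$ up to level $j$, and is alone afterwards. Adding it changes the clusters of the other points at boundedly many levels. Hence the second term contributes at most a constant times the Gaussian value of the first.

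Give $t_0$ mass $0$ and each other $t_i$ mass $1$. Add a particle of mass $\vartheta$, which belongs to the cluster of $t_k$ up to level $j$ and is alone afterwards. We obtain successively finer partitions $\pi_1,\dots,\pi_n$ of these $\ell+2$ particles.

For a given ordering of $t_0,\dots,t_\ell$, a cluster at level $i$ with $p$ of these points contains $p-1$ consecutive gaps, each at most $2^{-i}$. So the volume of the configurations with given partitions is at most a constant times the product of $2^{-(p-1)}$ over all levels and clusters. Combine this with the Gaussian expectation and the constant in $A_{k,j}^\vartheta$. At each level, the cluster of $t_0$ contributes $2^{\psi(\alpha s_0)-s_0}$, where $s_0$ is its mass. The extra particle contributes $2^{\vartheta\alpha^2}$ if it is alone. Any other cluster, of mass $s$, contributes $2^{\alpha^2s^2-s+1}$. Therefore
\[
\MoM(m,\alpha)\lesssim2^{m\alpha^2n}\sum_{\pi_1,\dots,\pi_n}2^{\Phi(\pi_1)+\dots+\Phi(\pi_n)},\qquad\Phi(\pi)=\tau_0(s_0)+\sum_{s>1}\tau(s).
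\]
The last sum is over the masses $s>1$ of the clusters not containing $t_0$, and
\[
\tau(s)=(s-1)(\alpha^2s-1),\qquad\tau_0(s)=\psi(\alpha s)-s-\alpha^2s .
\]

Suppose $m>1$, and let $\lambda=\max(0,\tau(m),\tau_0(m))/m$. By strict convexity, $\tau(s)<\lambda s$ for $1<s<m$ and $\tau_0(s)<\lambda s$ for $0<s<m$. So the maximum $\lambda m$ of $\Phi$ can be attained by only three partitions: all particles separate, all together except $t_0$, and all together. If $m\le1$, only the first and last of these exist.

A sequence $(\pi_i)$ is determined by its distinct terms and their durations. The durations of the partitions that are not maximizers give convergent geometric series. If there are $p$ maximizers, the sum over sequences is therefore $O(n^{p-1}2^{n\max\Phi})$. Thus
\[
\MoM(m,\alpha)\lesssim\sum_{r+j\le n}2^{m\alpha^2n+\tau_0(m)r+\tau(m)j},
\]
with only $j=0$ allowed when $m\le1$. For $m\ge1$, and also for $\alpha<1$, summing over $j$ gives the upper bound in \eqref{eq:goal}. We note for later use that \emph{with $e^{S_n(t)}$ in place of $|F(it)|^2$, this bound is unconditional}.

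\subsection{The remaining moments}

We are left with $\alpha\ge1$ and $a<\alpha$. For $t\in2^{-n}\mathbb Z\cap(0,1]$, let $\Fu_t$ be the maximum of $|F(it')|^2$ over $t'\in[t-2^{-n},t]$. Then $Z_\alpha\lesssim\|\Fu\|_\alpha$, where the norm is that of $\ell^\alpha$. Let $I_r$ be the set of these $t$ with $b(0,t)=r$. It has at most $2^{n-r}$ elements, and Lemma \ref{lem:dom} gives $\E\Fu_t^a\lesssim2^{\psi(a)r+a^2(n-r)}$ on it. As $\|\Fu\|_\alpha\le\|\Fu\|_a$, this settles the case $1<a<\alpha$.

For $a\le1$ we need a tail estimate for $R_r=e^{-S_r(0)}\|(\Fu_t)_{t\in I_r}\|_\alpha$.

\begin{lemma}\label{lem:tail}
Let $\alpha\ge1$, $h=n-r$ and $z\ge1$, and let $g>0$ be a function whose logarithm is $3$-Lipschitz. Then
\[
\E\big[g(S_r(0));R_r>e^zT_h\big]\lesssim\E g(G_r(0))\cdot e^{-z}\cdot\begin{cases}z^2,&\alpha=1,\\ 1+ze^{-cz/\sqrt{h+1}},&\alpha>1.\end{cases}
\]
\end{lemma}

\noindent\textbf{Proof:} We normalize $\E g(G_r(0))=1$. The case $h=0$ is immediate from Lemma \ref{lem:dom}, so let $h\ge1$. For $t\in(2^{-r-1},2^{-r}]$ put $V_k(t)=2\kappa k-S_{r+k}(t)+S_r(0)$. We use Lemma \ref{lem:dom} with $A=\{0,t\}$. The Gaussian counterpart $V$ of this path is independent of $G_r(0)$ and satisfies
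\begin{equation}\label{eq:tilt}
2^k\,\E\varphi(V_1,\dots,V_k)=\E\, e^{W_k}\varphi(W_1,\dots,W_k),
\end{equation}
where $W$ is a centred walk from $0$ with step variance $2\kappa$.

Let $c_k=\frac32\log\frac{h+1}{h+1-k}$. We have $0\le c_k-c_i\le\frac32\log(1+k-i)$ for $i\le k$. So on $[0,k]$ the sequence $c_i$ is within $C\log(2+\min(i,k-i))$ of its chord, whose slope is $O(k^{-1/2})$. Let $\mathcal B$ be the event that $V_k(t)<c_k-z$ for some $1\le k\le h$ and some $t\in2^{-r-k}\mathbb Z\cap(2^{-r-1},2^{-r}]$.

On $\mathcal B$, take such a pair with $k$ minimal. Rounding $t$ up to the coarser grids, and using \eqref{eq:path} with $r,r+k\in\Sigma$, we find
\[
V_i(t)\ge c_i-z-CH-C\min(i,k-i)^{1/20}\quad(i\le k),\qquad V_k(t)<c_k-z .
\]
There are fewer than $2^k$ choices of $t$. By \eqref{eq:dom}, \eqref{eq:tilt} and Lemma \ref{lem:ballot},
\[
\E[g(S_r(0));\mathcal B]\lesssim\sum_{k=1}^he^{c_k-z}zk^{-3/2}e^{-z/\sqrt k}\lesssim e^{-z}\big(1+ze^{-z/\sqrt h}\big).
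\]
The two terms come from $k\le h/2$ and $k>h/2$.

Off $\mathcal B$, every $t\in I_r$ satisfies the same lower bounds with $k=h$, and $D_t=V_h(t)-c_h+z\ge0$. By \eqref{eq:Fup},
\[
e^{-S_r(0)}\Fu_t\le4^h(h+1)^{-3/2}e^{z-D_t+CH}.
\]
The same three tools give, for $y\ge0$,
\[
\sum_{t\in I_r}\E\big[g(S_r(0))e^{2CH};\mathcal B^c,\ D_t\in[y,y+1]\big]\lesssim ze^{y-z}(1+y)e^{-|z-y|/\sqrt h}.
\]
If $\alpha=1$, summing over $y$ gives $\E[g(S_r(0))R_r;\mathcal B^c]\lesssim z^2T_h$, and Markov's inequality applies. If $\alpha>1$, let $\alpha'=\min(\alpha,2)$. On $\mathcal B^c\cap\{R_r>e^zT_h\}$ we have $\sum_te^{\alpha'(CH-D_t)}\ge1$. So this event contributes
\[
\lesssim ze^{-z}\sum_{y\ge0}(1+y)e^{-(\alpha'-1)y-|z-y|/\sqrt h}\lesssim ze^{-z-cz/\sqrt h}.\qed
\]

For $a\le1\le\alpha$ we have $\|\Fu\|_\alpha^a\le\sum_re^{aS_r(0)}R_r^a$. We integrate Lemma \ref{lem:tail} with $g(x)=e^{ax}$. If $a<1$, the $r$-th term has mean $O(2^{\psi(a)r}T_h^a)$.

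If $a=1<\alpha$, the range $z\le C'(h+1)$ contributes $O(2^{\psi(1)r}(h+1)T_h)$. For larger $z$, Markov's inequality for $\sum_t\Fu_t^{\alpha'}$ and Lemma \ref{lem:dom} bound the left side of Lemma \ref{lem:tail} by $O(e^{Ch-\alpha'z})\E g(G_r(0))$. This range is negligible if $C'$ is large. In both cases the $r$-th term has mean $O(2^{\psi(a)r}U_h)$, which completes the upper bound in \eqref{eq:goal}.

\subsection{The upper bounds in Theorem \ref{thm:max}}

For small $a$ we have shown that $\E Z_\alpha^a\lesssim T_n^a$. This gives tightness from above.

Now let $\alpha=\infty$ and $1\le z\le2\sqrt n$. Put $\phi(x)=(1+x_+)e^{-x_+}$, whose logarithm is $1$-Lipschitz, and $\xi_r=G_r(0)-2\kappa r$. We split according to $k=\lfloor S_r(0)\rfloor$ and use Lemma \ref{lem:tail} with $g(x)=e^{-3|x-k|}$, or just \eqref{eq:dom} when the resulting threshold is below $eT_{n-r}$. This gives
\[
\PP(Z_\infty>e^zT_n)\lesssim\sum_{r=0}^n\Big(\frac{n+1}{n+1-r}\Big)^{3/2}\E\phi(z-\xi_r).
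\]
If $\sigma\ne1$ then $\psi(1)=1$, so $\E e^{\xi_r}=2^{-r}$. Since $\phi(z-\xi)\lesssim z(1+|\xi|)e^{\xi-z}$, the sum is $O(ze^{-z})$.

If $\sigma=1$ then $\E e^{\xi_r/2}=1$. Under the law $\widetilde\E$ tilted by $e^{\xi_r/2}$, the walk $\xi$ has drift $\kappa$, and
$\E\phi(z-\xi_r)\lesssim e^{-z/2}\,\widetilde\E e^{-|z-\xi_r|/4}$.
The last expectations have a bounded sum over $r$, and are $O(e^{-cn})$ for $r>n/2$. So the sum is $O(e^{-z/2})$. It remains to take $z=2y+O(1)$.

\section{Proof of the lower bounds}\label{sec:lower}

GRH is not used in this section. Let $d_0$ be a large constant and $J=n-d_0$. Constants may depend on $d_0$ unless we say otherwise. If $\sigma\ne0$, let $I=[-1,1]$ and $I'=(0,\frac12]$; in this case $|F(-iu)|=|F(iu)|$. If $\sigma=0$, let $I=[0,1]$ and $I'=(\frac14,\frac12]$.

\subsection{From the Euler product to the $L$-function}

For $K\ge1$ let $\eta=K2^{-J}$, let $\omega_t(du)=\frac{\eta\,du}{\pi(\eta^2+(u-t)^2)}$, and put
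\[
\Fl_t=\Big(\int_I|F(iu)|^{p}\,\omega_t(du)\Big)^{2/p},\qquad p=\min(2\alpha,1),\qquad t\in\mathcal T:=2^{-J}\mathbb Z\cap I'.
\]
Since $\sum_t\omega_t(du)\lesssim N\,du$, Jensen's inequality gives $\|\Fl\|_\alpha\lesssim Z_\alpha$.

In \cite{ABR2}, the maximum of $\zeta$ is bounded below by noting that $\zeta$ divided by a finite Euler product has local average $1$. The following logarithmic version works for every exponent.

\begin{lemma}\label{lem:euler}
For every $R$ there is $K$ such that the following holds outside an event of probability $O(e^{-cN})$. If $t\in\mathcal T$ and $\sum_{j\le J}2^{(j-J)/2}M_j(t)\le R$, then $\Fl_t\ge\exp(\sum_{j\le J}Y_j(t)-2K)$.
\end{lemma}

\noindent\textbf{Proof:} Let $\Pi(z)=\exp\sum_{\nu_{p'}\le2^J}\sum_kc(p',k)e^{-k\nu_{p'}z}$ be the partial Euler product, and let $s=\frac12\sum_{j\le J}Y_j(t)$. We have $\log|\Pi(iu)|=\frac12\sum_{j\le J}Y_j(u)+O(1)$. By the definition of $M_j$ and the sub-mean value inequality,
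\[
\int|Y_j(u)-Y_j(t)|^2\omega_t(du)\le\eta\int\frac{|Y_j(u)-Y_j(t)|^2}{(u-t)^2}du\lesssim2^j\eta\,M_j(t)^2 .
\]
Hence $\Theta:=\int|\log|\Pi(iu)|-s|\,\omega_t(du)\le C(1+R\sqrt K)$.

The Dirichlet series of $F/\Pi-1$ has only frequencies greater than $2^J$. So both $F/\Pi$ and $e^{2^Jz}(F/\Pi-1)$ are analytic and of polynomial growth in $\Re z\ge0$. We apply Poisson's inequality to each of them at $\eta+it$, and use $1\le|F/\Pi|+|F/\Pi-1|$. With $f(u)=e^{-s}|F(iu)|$, this gives
\[
1\le e^{\int\log|F/\Pi|\,d\omega_t}+e^{-K}e^{\int\log(1+|F/\Pi|)\,d\omega_t}\le2e^{\Theta}\exp\int\log(f+e^{-K})\,d\omega_t .
\]
By Lemma \ref{lem:input}(c) and the inequalities of Jensen and Markov, $\int\log(2+|F(iu)|)(1+u^2)^{-1}du\le\varepsilon N$ outside an event of probability $O(e^{-c\varepsilon N})$. Also $|s|=O(\sqrt N)$ and $\eta N=O(K)$. So if $\varepsilon$ is small in terms of $K$, the range $u\notin I$ contributes at most $1$ to the last integral. It follows that
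$\int\log(f1_I+e^{-K})\,d\omega_t\ge-\Theta-2$.
By Jensen's inequality, and since $p\le1$,
\[
\int_If^p\,d\omega_t+e^{-pK}\ge e^{-p(\Theta+2)}\ge2e^{-pK}
\]
once $K$ is large in terms of $R$. \qed

\subsection{Histories and the second moment}

Let $t\in I'$ and $j\le J$. Put $r=b(0,t)$, $\Sigma=\{0,r,j,n\}$ and $d_i=\max(d_0,{\rm dist}(i,\Sigma))$. Call a level $i\le J$ \emph{active} if ${\rm dist}(i,\Sigma)\ge d_0$. A \emph{history} $\HH$ of $(t,j)$ is an intersection of boxes of levels $i=1,\dots,j$ and depths $d_i$. They have $A=\{t\}$, with $A'=\{t\}$ at active levels and $A'=\emptyset$ at the others. Let $s(\HH)$ be the sum of the left endpoints of the cells.

Distinct histories are disjoint, and on $\HH$ we have $S_j(t)=\sum_{i\le j}Y_i(t)=s(\HH)+O(1)$. By Lemma \ref{lem:sieve}, $\PP(\HH)$ is $1+O(1/d_0)$ times its Gaussian weight. In particular $\PP(\HH)\ge e^{-O(n^2)}$, so the exceptional event of Lemma \ref{lem:euler} is negligible even conditionally on $\HH$. Summing over the cells level by level gives, for $r\le j$,
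\begin{equation}\label{eq:hist}
\sum_\HH\PP(\HH)e^{as(\HH)}\gtrsim2^{\psi(a)r+a^2(j-r)} .
\end{equation}
We fix $R=2\sum_{i\ge0}2^{-i/2}(d_0+i)^{1/10}$ in Lemma \ref{lem:euler}. The lemma then applies whenever $M_i(t)\le2(n-i)^{1/10}$ for all $i\le J$.

Call a dyadic interval $v=(t_v-2^{-j},t_v]\subset I'$ \emph{admissible} if $t_v\ge2^{1-j}$ and $j\le n/2$.

\begin{lemma}\label{lem:second}
Let $\varepsilon>0$ and let $d_0$ be large enough. Let $v$ be admissible, let $v'$ be either half of $v$, and let $\HH$ be a history of $(t_v,j)$. Write $Z'=e^{-s(\HH)}\|(\Fl_t)_{t\in\mathcal T\cap v'}\|_\alpha$. Then
\[
\PP(Z'\ge cT_{n-j}\mid\HH)\ge1-\varepsilon .
\]
If $\alpha>1$, then also $\PP(Z'\ge ce^zT_{n-j}\mid\HH)\gtrsim ze^{-z}$ for $1\le z\le2\sqrt n$.
\end{lemma}

\noindent\textbf{Proof:} Keep the set $\Sigma$ of $(t_v,j)$. For $t\in\mathcal T\cap v'$, define a \emph{continuation} of $t$ like a history, but on the levels $j<i\le J$. The last $h=J-j-d_0+1$ of these are active. Let $\zeta(t)=(\zeta_k(t))_{k\le h}$ be the partial sums of the left endpoints of its cells. If $\HH$ holds and $t$ has a continuation, then \eqref{eq:cont} and Lemma \ref{lem:euler} give, off the exceptional event,
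\begin{equation}\label{eq:Flow}
\Fl_t\gtrsim e^{s(\HH)+\zeta_h(t)} .
\end{equation}

Let $\Gamma$ be a walk of $h$ bulk steps. Let $\Gamma^{(k)}$ share its first $k$ steps and be independent afterwards. For $f\ge0$, let $f_-$ be the infimum of $f$ over perturbations of size at most $1$. We will choose $f$ and numbers $\mu,\mu'$ so that, for $w\ge1$ and with constants independent of $d_0$,
\begin{equation}\label{eq:three}
\E f_-(\Gamma)\gtrsim\mu,\qquad\E f^w(\Gamma)\lesssim e^{Cw}\mu,\qquad\sum_{k=0}^h2^{-k}\,\E f^w(\Gamma)f^w(\Gamma^{(k)})\lesssim e^{Cw}\mu' .
\end{equation}
Let $\mathcal X$ be the average of $f(\zeta(t))$ over $t\in\mathcal T\cap v'$, where a point with no continuation counts as $0$. By Lemma \ref{lem:sieve}, $\E[\mathcal X\mid\HH]=(1+O(1/d_0))\mu_0$, where $\mu_0$ is the sum of $f$ against the Gaussian weights of the continuations.

Replacing one step by a step in $[-1,1]$ shows that
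\[
\E\big[f(\Gamma);\,|\Gamma_k-\Gamma_{k-1}|\in[w,w+1]\big]\lesssim e^{-cw^2}\E f^{w+2}(\Gamma).
\]
So the paths with a step outside all cells contribute $o(\mu)$ as $d_0\to\infty$. On the other paths, rounding changes the partial sums by at most $1$. Hence $\mu_0\gtrsim\mu$, uniformly in large $d_0$.

Two points at distance at least $2^{-j-d_0/2}$ are $d_i/2$-separated at every active level $i>j$. By Lemma \ref{lem:sieve}, the conditional mean of the corresponding product is $(1+O(1/d_0))\mu_0^2$. For closer pairs we use the last assertion of Lemma \ref{lem:dom}, with $j_*=j$. The proportion of pairs that are closer, and share exactly $k$ active steps, is $O(2^{-k-d_0/2})$. Therefore, with constants independent of $d_0$,
\begin{equation}\label{eq:second}
\E[\mathcal X^2\mid\HH]\le(1+O(1/d_0))\mu_0^2+O(2^{-d_0/2}\mu').
\end{equation}

\emph{The case $\alpha\le1$.} Put $V_k=(1+\alpha^2)\kappa k-\alpha\zeta_k$ and
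\[
f=2^he^{-V_h}\,1\{V_k\ge k^{1/10}-x_0-1\text{ for }k\le h\}.
\]
Let $p_h=1$ if $\alpha<1$ and $p_h=(h+1)^{-1/2}$ if $\alpha=1$. Take $\mu=p_h$ and $\mu'=p_h^2$. Under the law $\widetilde\E$ with density $2^he^{-V_h}$, the walk $V$ has drift $(1-\alpha^2)\kappa$. The first two bounds in \eqref{eq:three} are then clear for $\alpha<1$. For $\alpha=1$ they follow by summing Lemma \ref{lem:ballot} over endpoints, the lower bound being applied to $x_0+V_k-2kh^{-9/10}$. Conditioning on the first $k$ steps bounds the $k$-th term of the third sum by a constant times
\[
e^{Cw}p_{h-k}^2\,\widetilde\E\big[e^{-V_k}(1+|V_k|)^4;V_k\ge k^{1/10}-Cw\big]\lesssim e^{C'w}p_{h-k}^2\,e^{-k^{1/10}/2}.
\]
This proves \eqref{eq:three}. By \eqref{eq:second} and Chebyshev's inequality, $\mathcal X\gtrsim p_h$ with conditional probability at least $1-\varepsilon/2$. On this event $\sum_te^{\alpha\zeta_h(t)}\gtrsim2^{(1+\alpha^2)h}p_h=T_h^\alpha$, and \eqref{eq:Flow} concludes.

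\emph{The case $\alpha>1$.} Let $x_0\le z\le4\sqrt h$. Put $V_k=2\kappa k-\zeta_k$, $\widehat V_k=z+V_k-\frac{3k}{2h}\log h$ and
\[
f=2^h\,1\{\widehat V_k\ge\ang k^{1/10}-1\text{ for }k\le h,\ \widehat V_h\le x_0+2\},\qquad\mu=\mu'=ze^{-z}.
\]
The first two bounds in \eqref{eq:three} follow from \eqref{eq:tilt} and Lemma \ref{lem:ballot}. After the same change of measure, the $k$-th term of the third sum is the expectation of $e^{V_h+V_h'-V_k}$ on the enlarged events for both paths. We condition on $V_k$ and apply Lemma \ref{lem:ballot}, with a flat barrier, to each of the three branches. The term is
\[
\lesssim e^{Cw}ze^{-z}\,e^{-\ang k^{1/10}/2}\ \frac{h^{3-3k/(2h)}}{(k+1)^{3/2}(h-k+1)^3}.
\]
The fraction is bounded, since $h^{1-k/h}\le h-k+1$. This proves \eqref{eq:three}.

By \eqref{eq:second} and the Cauchy--Schwarz inequality, $\PP(\mathcal X>0\mid\HH)\gtrsim ze^{-z}$. For $z=x_0$ this probability is at least $1-\varepsilon/2$ when $d_0$ is large. If $\mathcal X>0$, then $e^{\zeta_h(t)}\gtrsim e^zT_h$ for some $t$, and we use \eqref{eq:Flow}. The range $z<x_0$ follows by monotonicity. \qed

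\medskip
Take $v=(\frac14,\frac12]$. Then $(t_v,2)$ has a single history, of probability $1-O(1/d_0)$. So Lemma \ref{lem:second} proves tightness from below in Theorem \ref{thm:max}, and also
\begin{equation}\label{eq:bulktail}
\PP(Z_\alpha\ge ce^zT_n)\gtrsim ze^{-z}\qquad(\alpha>1,\ 1\le z\le2\sqrt n).
\end{equation}

\subsection{The contribution of the central point}

\begin{lemma}\label{lem:edge}
Let $\sigma\ne0$, and let $a_*=(\beta-\sigma)/2$ be the positive root of $\psi(s)=\beta s$. Then
$\PP(Z_\alpha\ge ce^zT_n)\gtrsim e^{-a_*z}$ for $1\le z\le cn$.
\end{lemma}

\noindent\textbf{Proof:} We may assume that $z$ is large. The walk $\xi_r=G_r(0)-\beta\kappa r$ has negative drift, and $\E e^{a_*\xi_r}=1$. After tilting by $e^{a_*\xi_r}$ its drift is $2a_*\kappa$. Let $r$ run over the multiples of a large integer $L$ with $|2a_*\kappa r-z|\le\sqrt z$. There are $\asymp\sqrt z/L$ of them.

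Let $\mathcal E_r$ be the union of the histories of $(2^{-r},r+1)$ with $|s(\HH)-\beta\kappa r-z|\le2$. By tilting, the Gaussian steps at the active levels have a sum in $\beta\kappa r+[z,z+1]$ with probability $\asymp e^{-a_*z}z^{-1/2}$. Given this sum, each step is Gaussian with bounded mean and variance. So with conditional probability at least $\frac12$ all of them lie in cells. Thus $\PP(\mathcal E_r)\gtrsim e^{-a_*z}z^{-1/2}$.

By Lemma \ref{lem:second} for $v=(2^{-r-1},2^{-r}]$, there is $\mathcal E_r'\subset\mathcal E_r$, of at least half the probability, on which $Z_\alpha\gtrsim e^z2^{\beta r}T_{n-r}\ge e^zT_n$.

On $\mathcal E_r$ we have $S_r(0)=\beta\kappa r+z+O(1)$, by \eqref{eq:cont}. So \eqref{eq:dom}, with $A=\{0\}$, gives
\[
\PP(\mathcal E_r\cap\mathcal E_{r'})\lesssim e^{-a_*z}z^{-1/2}e^{-c(r'-r)}\qquad(r<r').
\]
For large $L$, Bonferroni's inequality yields $\PP(\bigcup\mathcal E'_r)\gtrsim e^{-a_*z}$. \qed

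\medskip
For $\sigma=1$ and $\alpha=\infty$ we have $a_*=\frac12$. Lemma \ref{lem:edge} and \eqref{eq:bulktail}, with $z=2y+O(1)$, therefore complete the proof of Theorem \ref{thm:max}.

\subsection{The lower bounds in Theorem \ref{thm:mom}}

For $t\in\mathcal T$, let $X_t=e^{S_J(t)}$ if a history of $(t,J)$ occurs and the exceptional event of Lemma \ref{lem:euler} does not. Let $X_t=0$ otherwise. Then $\|X\|_\alpha\lesssim Z_\alpha$, and \eqref{eq:hist} gives
\begin{equation}\label{eq:one}
\E X_t^a\gtrsim2^{\psi(a)r+a^2(n-r)},\qquad r=b(0,t).
\end{equation}
If $\psi(a)>\rho+m$, then $\sigma\ne0$ and the single point $t=2^{-J}$ proves \eqref{eq:goal}. We now assume $\psi(a)\le\rho+m$. When $\sigma=0$ only $r=1$ is available. This is enough, because the inequality is then always strict.

\emph{Case 1: $a<a_c$.} Here $U_n=T_n^a$, and tightness gives $\E Z_\alpha^a\gtrsim U_n$. If $\psi(a)=\rho+m$, then $a=a_*$, and integrating Lemma \ref{lem:edge} gives $\E Z_\alpha^a\gtrsim nU_n$.

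\emph{Case 2: $a>a_c$, or $a=\alpha=1$.} Here $U_h=2^{(1+a^2)h}$. Let $\mathcal S$ be the right side of \eqref{eq:goal}. Summing \eqref{eq:one} gives $\E\|X\|_a^a\gtrsim\mathcal S$, which suffices if $\alpha\le a$. If $\alpha>a>1$, H\"older's inequality gives
\[
\mathcal S\lesssim\E\|X\|_a^a\le\big(\E\|X\|_\infty^a\big)^{1-1/a}\big(\E\|X\|_1^a\big)^{1/a}.
\]
When $X_t\ne0$ we have $S_n(t')=S_J(t)+O(1)$ for $|t-t'|\le2^{-J}$. So $\|X\|_1\lesssim N\int_0^1e^{S_n(t)}dt$. The unconditional bound of Section \ref{sec:cluster}, with $(a,1)$ in place of $(m,\alpha)$, gives $\E\|X\|_1^a\lesssim\mathcal S$. Hence $\E\|X\|_\infty^a\gtrsim\mathcal S$.

\emph{Case 3: $a=1<\alpha$.} Our assumption forces $\psi(1)=1<2=\rho+m$. Integrating \eqref{eq:bulktail} gives $\E Z_\alpha\gtrsim nT_n\asymp U_n$.

\emph{Case 4: $\alpha<1$ and $a=1/\alpha$.} Here $m>1$ and $\beta a=1+a^2$. Put $Z(v)=\sum_{t\in\mathcal T\cap v}\Fl_t^\alpha$. If $v',v''$ are the halves of $v$, then
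\[
Z(v)^m-Z(v')^m-Z(v'')^m\ge(2^m-2)\min\big(Z(v'),Z(v'')\big)^m .
\]
The left sides telescope over the dyadic subintervals of $I'$, and we keep only the admissible $v$. Suppose $v$ has length $2^{-j}$ and $b(0,t_v)=r<j$. By Lemma \ref{lem:second} with $\varepsilon=\frac14$ and by \eqref{eq:hist}, the right side has mean $\gtrsim2^{\psi(a)r+a^2(j-r)}T_{n-j}^a$. There are $2^{j-r-1}$ such intervals. Therefore
\[
\E Z_\alpha^a\gtrsim\sum_{1\le r<j\le n/2}2^{\psi(a)r+(1+a^2)(n-r)} .
\]
This is $\gtrsim U_n$, and it is $\gtrsim nU_n$ when $\psi(a)=1+a^2$. The proof of Theorem \ref{thm:mom} is complete. \qed

\section{Implications}

\subsection{Orthogonal Families}

In \cite{CFK} the value $m=2$ is exceptional, being the only one with two transitions. Theorem \ref{thm:mom} explains this. Let $\phi_0=(1+\sqrt5)/2$. The central exponent $2a^2-a-m$ overtakes $a^2+1-m$ at $a=\phi_0$. So for $m>1$ there is an intermediate phase $m^{-1/2}<\alpha<\phi_0/m$ exactly when $m<\phi_0^2\approx2.618$, and $2$ is the only integer in this range. At $(m,\alpha)=(\phi_0^2,1/\phi_0)$ three phases meet, and $\MoM\asymp N(\log N)^2$. At $\alpha=1$ the transition $m=\phi_0$ matches the one that Harper \cite{Har18} found for Rademacher multiplicative functions.

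\subsection{Symplectic Families}

For quadratic Dirichlet $L$-functions, Theorem \ref{thm:mom} gives, under GRH,
\[
\E\max_{0\le t\le1}|L(\tfrac12+it,\chi_D)|^k\asymp\begin{cases}(\log X)^k(\log\log X)^{-3k/4},&0<k<1,\\ \log X\,(\log\log X)^{1/4},&k=1,\\ (\log X)^{k(k+1)/2},&k>1.\end{cases}
\]
The lower bounds are unconditional, and so is the whole statement for (F4), with $N$ in place of $\log X$. The typical maximum has the same size as for the zeta function, but its mean is larger than its median by a factor of order $\log\log X$. Thus the tail $ye^{-2y}$ of \cite{FHK,FK} does not extend to symplectic families on an interval reaching the central point. Similarly $\MoM(\frac12,1)\asymp N^{1/2}(\log N)^{3/4}$. This is the counterpart, for actual $L$-functions, of the exponent $3/4$ found in \cite{AGH} for random completely multiplicative functions.

\begin{thebibliography}{99}\small
\bibitem{ABR1} L.-P. Arguin, P. Bourgade, M. Radziwi\l\l, The Fyodorov--Hiary--Keating conjecture. I, arXiv:2007.00988.
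\bibitem{ABR2} L.-P. Arguin, P. Bourgade, M. Radziwi\l\l, The Fyodorov--Hiary--Keating conjecture. II, arXiv:2307.00982.
\bibitem{AOR} L.-P. Arguin, F. Ouimet, M. Radziwi\l\l, Moments of the Riemann zeta function on short intervals of the critical line, Ann. Probab. 49 (2021).
\bibitem{AN} T. Assiotis, J. Najnudel, Moments of C$\beta$E field partition function, Sine$_\beta$ correlations and stochastic zeta, arXiv:2602.08739.
\bibitem{Ath} C. Atherfold, The $\beta=2$ partition function of Dirichlet $L$-functions and typical maxima, arXiv:2608.09906.
\bibitem{AGH} C. Atherfold, M. Gerspach, J. Hamdan, Low moments of sums of extended Rademacher random multiplicative functions, arXiv:2611.05492.
\bibitem{Bra} M. Bramson, Maximal displacement of branching Brownian motion, Comm. Pure Appl. Math. 31 (1978).
\bibitem{BFKR} H. M. Bui, A. Florea, J. P. Keating, E. Roditty-Gershon, Moments of quadratic twists of elliptic curve $L$-functions over function fields, Algebra Number Theory 14 (2020).
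\bibitem{Cha} V. Chandee, Explicit upper bounds for $L$-functions on the critical line, Proc. Amer. Math. Soc. 137 (2009).
\bibitem{CFK} T. Claeys, J. Forkel, J. P. Keating, Moments of moments of the characteristic polynomials of random orthogonal and symplectic matrices, Proc. R. Soc. A 479 (2023).
\bibitem{Cur} M. J. Curran, Freezing transition and moments of moments of the Riemann zeta function, arXiv:2301.10634.
\bibitem{DE} P. Diaconis, S. N. Evans, Linear functionals of eigenvalues of random matrices, Trans. Amer. Math. Soc. 353 (2001).
\bibitem{Fahs} B. Fahs, Uniform asymptotics of Toeplitz determinants with Fisher--Hartwig singularities, Comm. Math. Phys. 383 (2021).
\bibitem{FH} K. Ford, H. Halberstam, The Brun--Hooley sieve, J. Number Theory 81 (2000).
\bibitem{FHK} Y. V. Fyodorov, G. A. Hiary, J. P. Keating, Freezing transition, characteristic polynomials of random matrices, and the Riemann zeta function, Phys. Rev. Lett. 108 (2012).
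\bibitem{FK} Y. V. Fyodorov, J. P. Keating, Freezing transitions and extreme values: random matrix theory, $\zeta(1/2+it)$ and disordered landscapes, Phil. Trans. R. Soc. A 372 (2014).
\bibitem{GZ} P. Gao, L. Zhao, Shifted moments of quadratic Dirichlet $L$-functions, arXiv:2406.18024; see also arXiv:2408.02880 and arXiv:2412.12515.
\bibitem{Har13} A. J. Harper, Sharp conditional bounds for moments of the Riemann zeta function, arXiv:1305.4618.
\bibitem{Har18} A. J. Harper, Moments of random multiplicative functions, II: High moments, arXiv:1804.04114.
\bibitem{Har19} A. J. Harper, On the partition function of the Riemann zeta function, and the Fyodorov--Hiary--Keating conjecture, arXiv:1906.05783.
\bibitem{Har23} A. J. Harper, The typical size of character and zeta sums is $o(\sqrt x)$, arXiv:2301.04390.
\bibitem{HB} D. R. Heath-Brown, A mean value estimate for real character sums, Acta Arith. 72 (1995).
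\bibitem{HS} Y. Hu, Z. Shi, Minimal position and critical martingale convergence in branching random walks, and directed polymers on disordered trees, Ann. Probab. 37 (2009).
\bibitem{HR} C. P. Hughes, Z. Rudnick, Mock-Gaussian behaviour for linear statistics of classical compact groups, J. Phys. A 36 (2003).
\bibitem{IK} H. Iwaniec, E. Kowalski, \emph{Analytic Number Theory}, Amer. Math. Soc., 2004.
\bibitem{KS} N. M. Katz, P. Sarnak, Zeroes of zeta functions and symmetry, Bull. Amer. Math. Soc. 36 (1999).
\bibitem{LNPZ} G. Lambert, J. Najnudel, E. Paquette, O. Zeitouni, The mass of the critical C$\beta$E chaos, arXiv:2611.38764.
\bibitem{Rob} M. I. Roberts, A simple path to asymptotics for the frontier of a branching Brownian motion, Ann. Probab. 41 (2013).
\bibitem{Sou} K. Soundararajan, Moments of the Riemann zeta function, Ann. of Math. 170 (2009).
\bibitem{SY} K. Soundararajan, M. P. Young, The second moment of quadratic twists of modular $L$-functions, J. Eur. Math. Soc. 12 (2010).
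\bibitem{Vaa} J. D. Vaaler, Some extremal functions in Fourier analysis, Bull. Amer. Math. Soc. 12 (1985).
\end{thebibliography}

\end{document}
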